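\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}

\begin{document}

\title[Generic ergodicity near an arbitrary conservative map]{Generic ergodicity near an arbitrary\\ volume-preserving map}
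\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least four and $T\colon M\to M$ any measurable map that preserves the volume. We prove that $h\circ T$ is ergodic for a generic volume-preserving $C^1$ diffeomorphism $h$, and that the Oxtoby--Ulam theorem holds in the Lipschitz topology. We also locate the critical regularity of $h$. If $Dh$ is required to have the modulus of continuity $\exp(-c\sqrt{\log(1/t)})$, the statement about $h\circ T$ is true for small $c$ and false for large $c$.
\end{abstract}

\maketitle
\tableofcontents

{\small\noindent\emph{MSC2020:} primary 37A25, 37C20; secondary 37A05, 60H10.\\
\emph{Keywords:} generic ergodicity; bi-Lipschitz homeomorphism; stochastic flow.}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d$ whose volume $\mu$ has total mass one. We call a Borel map $T\colon M\to M$ \emph{conservative} if $T_*\mu=\mu$; it need not be continuous or invertible. Oxtoby and Ulam \cite{OU} proved that, for $d\ge2$, a generic conservative homeomorphism is ergodic. In the $C^\infty$ topology this fails, because of Herman's persistent invariant tori \cite{Y}. For conservative $C^1$ diffeomorphisms, generic transitivity was obtained in \cite{BC} and generic ergodicity under positive entropy in \cite{ACW}. Tang and Li \cite{TL} have recently removed the hypothesis on the entropy.

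The proof in \cite{TL} first replaces the map by a smooth one, using \cite{Av}, and then follows pairs of nearby orbits. It therefore leaves out classes in which smooth maps are not dense, such as the bi-Lipschitz homeomorphisms with the Lipschitz topology. (See \cite{AABT} for the analogous problem in Sobolev classes.) One question contains all these cases: \emph{can every conservative map be made ergodic by composing it with a diffeomorphism close to the identity, and in how strong a topology?}

To state the answer, consider for $c\ge0$ the function
$$\omega_c(t)=\exp\Big(-c\sqrt{\log^+(1/t)}\Big).$$
Let $\DD_c$ be the space of conservative $C^1$ diffeomorphisms $h$ such that $|Dh(x)-Dh(y)|=O(\omega_c(|x-y|))$ in charts, with the corresponding norm topology. Thus $\DD_0$ is the usual space of conservative $C^1$ diffeomorphisms, and every $C^{1+\alpha}$ topology is finer than that of every $\DD_c$.

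\begin{maintheorem}\label{A}
Assume that $d\ge4$ and $0\le c\le 1/25$. For every conservative map $T$, the set of $h\in\DD_c$ such that $h\circ T$ is ergodic is residual in $\DD_c$.
\end{maintheorem}

The perturbations behind this theorem also give:

\begin{maincorollary}\label{lip}
If $d\ge4$, a generic conservative bi-Lipschitz homeomorphism of $M$, for the Lipschitz topology, is ergodic. The same holds for a generic conservative Lipschitz map.
\end{maincorollary}

The modulus in Theorem~\ref{A} is optimal up to the value of $c$.

\begin{maintheorem}\label{B}
Assume that $d\ge3$. There are $c_1=c_1(d)$ and a conservative homeomorphism $T$ of $M$ such that, for each $c\ge c_1$, the map $h\circ T$ is non-ergodic for all $h$ in a neighborhood of the identity in $\DD_c$.
\end{maintheorem}

In particular, non-ergodicity can survive all $C^{1+\alpha}$-small perturbations, however small $\alpha$ and however large $d$ may be. The invariant set in Theorem~\ref{B} does not come from KAM theory.

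Families of the form $\{h\circ T\}$ were studied in \cite{LSSW}, with $h$ a rotation of the sphere, in order to compare random and deterministic iteration. Our $h$ is also drawn at random, once, and then kept fixed along the orbit. Its law and the time needed to equidistribute a given observable do not depend on $T$ (Proposition~\ref{main}).

We do not prove Theorem~\ref{A} in dimensions $2$ and $3$, and we do not find the critical value of $c$. Moreover, the map in Theorem~\ref{B} is not a diffeomorphism, so that theorem does not decide whether $C^r$-generic diffeomorphisms are ergodic.

\section{Framework}

With an independent perturbation at each iterate, ergodicity would be easy. A fixed perturbation is met again whenever the orbit comes back near its past, and nothing is known about the returns of $T$. We handle this by a comparison with maps that do not preserve the volume.

Suppose that the averages of $f=\dv Y$ were positive along many orbits. After adding a small drift $vY$ to the perturbation, the Jacobian would grow exponentially along such orbits, which is impossible on a space of finite volume. On the other hand, an orbit segment only feels $Y$ at finitely many points. There $Y$ agrees with a divergence-free field of moderate size (Section~\ref{second}), so the drift can be absorbed in the conservative noise (Section~\ref{comparison}). The price depends only weakly on the least distance between the points, and a rough lower bound for that distance is enough (Section~\ref{first}).

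Several ingredients come from elsewhere. Random conservative perturbations supported in balls of many radii, and estimates of their close returns, are used in \cite{TL}. Comparing a measure with two opposite deformations of it is Pfister's method for the Mermin--Wagner theorem \cite{Pf}. The identity satisfied by the Jacobian is the one behind the fluctuation relations \cite{Ja,ES}. The duality between the divergence equation and weighted Poincar\'e inequalities is discussed in \cite{DMRT}. Finally, the example in Section~\ref{example} adapts an idea of quantum control, where errors are cancelled by averaging over a finite group \cite{VKL} and the procedure is then nested \cite{KL}.

\section{Preliminaries}

\subsection{The spaces $\DD_c$}

Embed $M$ isometrically in a Euclidean space. For a vector-valued function $u$ on $M$, or on a cube, put
$$[Du]_c=\sup_{x\ne y}\frac{|Du(x)-Du(y)|}{\omega_c(|x-y|)},\qquad \|u\|_c=\|u\|_{C^1}+[Du]_c,$$
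using a finite atlas in the first case. The space $\DD_c$ is closed in the Banach space defined by this norm, so it is a Baire space. For $L\ge1$ we have
\begin{equation}\label{doubling}
\omega_c(t)\le\omega_c(Lt)\le e^{c\sqrt{\log L}}\,\omega_c(t).
\end{equation}
It follows that $u\mapsto u\circ h$ is a bounded operator for each $h\in\DD_c$. Treating separately the cases $|x-y|\ge s$ and $|x-y|<s$, we also get
\begin{equation}\label{interp}
\|u\|_c\le \frac{C}{\omega_c(s)}\big(\|u\|_{C^1}+s\|u\|_{C^2}\big)\qquad(0<s\le1).
\end{equation}

\subsection{Ergodic averages}\label{averages}

Every point has a chart that carries $\mu$ to Lebesgue measure \cite{Mo}. A \emph{box} is an open cube $U$ whose closure lies in such a chart, together with a smaller concentric closed cube $U'$. Fix finitely many boxes such that the interiors of the cubes $U'$ cover $M$. In each box fix a countable $C^1$-dense subset of the smooth vector fields $Y$ supported in $U'$. The resulting functions $f=\dv Y$ will be called \emph{test functions}. Write
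$$A_N(T)f=\frac1N\sum_{n=1}^N f\circ T^n,\qquad \mathcal E_f(T)=\inf_{N\ge1}\|A_N(T)f\|_{L^1}.$$

\begin{lemma}\label{criterion}
On the set of conservative maps, each $\mathcal E_f$ is upper semicontinuous for convergence in measure. If $\mathcal E_f(T)=0$ for all test functions $f$, then $T$ is ergodic.
\end{lemma}

\begin{proof}
If $T_i\to T$ in measure, the isometries $u\mapsto u\circ T_i$ of $L^1$ converge strongly, as one checks on continuous functions. So do their powers. Hence $\mathcal E_f$ is an infimum of continuous functions.

If $u$ is bounded and $T$-invariant, then $\int uf\,d\mu=\int u\,A_N(T)f\,d\mu$ for all $N$. Under the hypothesis, $\int u\dv Y\,d\mu=0$ for all smooth $Y$ supported in $U'$. So $u$ is almost everywhere constant on each $U'$, and therefore on $M$.
\end{proof}

\subsection{Stochastic flows}\label{sde}

Let $(V_\alpha)_{\alpha\in\mathbb N}$ be smooth divergence-free vector fields on $\R^d$, supported in a cube $U$, such that $\sup_x\sum_\alpha|D^iV_\alpha(x)|^2<\infty$ for $i\le5$. Let $Y$ be a smooth vector field supported in $U$, let $v\in\R$, and let $B^\alpha$ be independent Brownian motions. By \cite[Chapter 4]{Ku}, the Stratonovich equation
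\begin{equation}\label{flow}
d\varphi^v_t=\sum_\alpha V_\alpha(\varphi^v_t)\circ dB^\alpha_t+vY(\varphi^v_t)\,dt,\qquad\varphi^v_0=\id,
\end{equation}
has pathwise unique solutions. They form a continuous family of $C^3$ diffeomorphisms, equal to the identity outside $U$, whose derivatives solve the differentiated equations. The Jacobian is given by Liouville's formula
\begin{equation}\label{liouville}
\det D\varphi^v_1(x)=\exp\Big(v\int_0^1\dv Y(\varphi^v_t(x))\,dt\Big).
\end{equation}
In It\^o form, equation \eqref{flow} has the additional drift $b=\frac12\sum_\alpha DV_\alpha\, V_\alpha$.

We use two more classical facts (see \cite{DZ,RY}). The first is Girsanov's theorem. If $a_t$ is a bounded predictable process in $\ell^2$ and the probability is multiplied by
$$\exp\Big(\sum_\alpha\int_0^1a^\alpha_t\,dB^\alpha_t-\frac12\int_0^1|a_t|^2dt\Big),$$
then the processes $B^\alpha_t-\int_0^ta^\alpha_r\,dr$ become independent Brownian motions on $[0,1]$. The second is the Burkholder--Davis--Gundy inequality for continuous local martingales starting at $0$: for $p\ge2$, one has $\|\sup_t|\mathcal M_t|\|_{L^p}\le Cp\,\|\langle\mathcal M\rangle^{1/2}\|_{L^p}$.

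\section{A robustly non-ergodic example}\label{example}

This section proves Theorem~\ref{B} and is independent of the following ones.

\subsection{Construction of $T$}

Let $G$ be the group of rotations that preserve the cube $[-1,1]^d$. Denote its order by $m$, list its elements as $\gamma_0=I,\gamma_1,\dots,\gamma_{m-1}$, and put $\gamma_m=I$. Since $d\ge3$, a matrix that commutes with the diagonal elements of $G$ is diagonal. If it commutes with all of $G$, it is scalar. Moreover, $G$ fixes no non-zero vector. Therefore, for every vector $a$ and every matrix $A$,
\begin{equation}\label{schur}
\sum_{l=1}^m\gamma_l^{-1}a=0,\qquad\sum_{l=1}^m\gamma_l^{-1}A\gamma_l=\frac md\,(\tr A)\,I.
\end{equation}

Put $c_1=2\log(16m)$ and $k_j=2^{j+j_0}$, where $j_0$ is so large that $\sum_{j\ge0}(d^2+2d)/k_j<1$. We define finite families $\mathcal Q_j$ of disjoint closed cubes of half-side $\delta_j$, and denote the union of $\mathcal Q_j$ by $B_j$. The family $\mathcal Q_0$ consists of a single cube $Q_0$ in a box, with $\sqrt d\,\delta_0\le1$ and $\mu(Q_0)<1$.

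Given $Q\in\mathcal Q_j$, place the origin at its center and divide $Q$ into $k_j^d$ equal cubes. Discard those whose center has two coordinates of equal absolute value; their proportion is at most $d^2/k_j$. As $k_j$ is even, $G$ acts freely on the remaining cubes. Choose one cube $S$ in each orbit. Let $S'$ and $S''$ be the cubes concentric with $S$ and smaller by the factors $1-1/k_j$ and $1-2/k_j$. The family $\mathcal Q_{j+1}$ consists of all the cubes $S''$. Thus
\begin{equation}\label{sizes}
\delta_{j+1}\ge\frac{\delta_j}{2k_j},\qquad\sqrt d\,\delta_j\le2^{-j^2/2},\qquad
1-\frac{d^2+2d}{k_j}\le\frac{m\,\mu(B_{j+1})}{\mu(B_j)}\le1.
\end{equation}

Take a conservative diffeomorphism $P_j$, supported in the interior of $B_j$, such that for every chosen $S$
$$P_j=\gamma_{l+1}\gamma_l^{-1}\quad\text{on }\gamma_lS',\qquad 0\le l<m.$$
To obtain it, extend these orientation-preserving isometries to small disjoint neighborhoods of the cubes $\gamma_lS'$. By the disk theorem they extend further to a diffeomorphism supported in the interior of $Q$. Moser's theorem \cite{Mo}, applied in the connected complement of the cubes, then corrects the volume.

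Let $T_0=\id$ and $T_{j+1}=T_j\circ P_j$. By induction, $T_j$ is a Euclidean isometry on each cube of $\mathcal Q_j$. Hence $T_{j+1}$ and $T_{j+1}^{-1}$ are within $O(\delta_j)$ of $T_j$ and $T_j^{-1}$. The sequence $T_j$ therefore converges to a conservative homeomorphism $T$, and $T=T_j$ outside $B_j$.

\subsection{The return maps}

Fix $c\ge c_1$ and a small $\eta>0$. Every $h$ near the identity in $\DD_c$ satisfies, on $Q_0$,
$$|h-\id|\le\eta\delta_0,\qquad|Dh-I|\le\eta,\qquad[Dh]_c\le\eta^2.$$
For such an $h$, write $g_j=h\circ T_j$ and $\eta_j=4^{-j}\eta$.

\begin{lemma}\label{returns}
If $\eta$ is small enough, the following hold for all $j$.
\begin{itemize}
\item[(a)] $g_j^i(B_j)\cap B_j=\emptyset$ for $0<i<m^j$.
\item[(b)] On each $Q\in\mathcal Q_j$, the map $F_j=g_j^{m^j}$ is $C^1$ with Jacobian $1$, and
$$|F_j-\id|\le\eta_j\delta_j,\qquad|DF_j-I|\le\eta_j,\qquad[DF_j]_c\le(2m)^j\eta^2.$$
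\end{itemize}
Moreover, the compact sets $K_j=\bigcup_{0\le i<m^j}g_j^i(B_j)$ decrease with $j$.
\end{lemma}

\begin{proof}
The case $j=0$ is the assumption on $h$. Suppose that (a) and (b) hold for $j$. Fix $Q\in\mathcal Q_j$, centered at the origin, and a chosen cube $S\subset Q$. Since $g_{j+1}=g_j\circ P_j$ and $P_j$ is the identity outside $B_j$, item (a) gives $g_{j+1}^{m^j}=F_j\circ P_j$ on $Q$.

Put $\Phi_l=\gamma_l^{-1}F_j\gamma_l$. For $x\in S''$, let $w_0=x$ and $w_l=\Phi_l(w_{l-1})$. If $m\eta\le4^{-j_0}$, then $|w_l-x|\le m\eta_j\delta_j\le\delta_j/k_j^2$ for $l\le m$, so all the $w_l$ belong to $S'$. By the definition of $P_j$,
$$g_{j+1}^{\,lm^j}(x)=\gamma_lw_l\in\gamma_lS',\qquad0\le l\le m.$$
Between these times the orbit runs through $K_j\setminus B_j$. For $0<l<m$, the cube $\gamma_lS'$ does not meet $B_{j+1}$. This proves (a) for $j+1$ and the inclusion $K_{j+1}\subset K_j$. It also shows that $F_{j+1}=\Phi_m\circ\dots\circ\Phi_1$ on $S''$.

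Write $F_j(y)=y+a+Ay+r(y)$, where $r(0)=0$ and $Dr(0)=0$. By \eqref{sizes} and the choice of $c_1$, we have $\omega_c(\sqrt d\,\delta_j)\le e^{-cj/2}\le(16m)^{-j}$. Hence $|Dr|\le8^{-j}\eta^2$ on $Q$. Since $\det(I+A)=1$, we have $\tr A=O(\eta_j^2)$. Expanding the composition and using \eqref{schur}, we obtain
\begin{align*}
F_{j+1}(x)-x&=\sum_{l=1}^m\gamma_l^{-1}\big(a+A\gamma_lx+r(\gamma_lx)\big)+O(\eta_j^2\delta_j)=O(8^{-j}\eta^2\delta_j),\\
DF_{j+1}(x)-I&=\sum_{l=1}^m\gamma_l^{-1}A\gamma_l+O(8^{-j}\eta^2)+O(\eta_j^2)=O(8^{-j}\eta^2),
\end{align*}
with constants that depend only on $d$. As $\delta_j\le2^{j+j_0+1}\delta_{j+1}$, the first two inequalities of (b) follow for $j+1$, once $\eta$ is smaller than a constant independent of $j$. Finally, the chain rule and \eqref{doubling} give
$$[DF_{j+1}]_c\le m(1+\eta)^me^{c\sqrt{m\eta}}\,[DF_j]_c\le2m\,[DF_j]_c.\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

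Let $g=h\circ T$ and $K=\bigcap_jK_j$. By Lemma~\ref{returns}(a), $\mu(K_j)=m^j\mu(B_j)$. So \eqref{sizes} yields $0<\mu(K)\le\mu(Q_0)<1$. Since $g=g_j$ outside $B_j$, the map $g$ sends every level of the tower $K_j$, except perhaps the first and the last, into $K_j$. Therefore
$$\mu(g(K)\setminus K)\le2\mu(B_j)+\mu(K_j\setminus K)\longrightarrow0.$$
Thus $K$ is invariant modulo a null set, and $g$ is not ergodic.\qed

\section{Local perturbations}

From now on $d\ge4$. Let $\zeta$ be a smooth function supported in the open unit ball and equal to $1$ on the ball of radius $3/4$. For each $i$ choose $l\ne i$ and put $w_i=\partial_l(\zeta x_l)e_i-\partial_i(\zeta x_l)e_l$. For $\xi\in\R^d$, the field $w_\xi=\sum_i\xi_iw_i$ is divergence-free, is supported in the unit ball, and equals $\xi$ on the ball of radius $3/4$.

\subsection{1st perturbation lemma}\label{first}

The first perturbation keeps the points of an orbit segment apart. The exponent $(\log N)^2$ below is the origin of the modulus $\omega_c$ in Theorem~\ref{A}.

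\begin{lemma}\label{separation}
For every large $N$ there is a random smooth conservative diffeomorphism $\psi$ with the following properties.
\begin{itemize}
\item[(a)] $\|\psi-\id\|_{C^1}\le N^{-1/2}$ and $\|\psi-\id\|_{C^2}\le e^{3(\log N)^2}$.
\item[(b)] Let $S$ be any conservative map, and let $z_0$ have law $\mu$ and be independent of $\psi$. With probability at least $1-1/N$, the points $z_n=(\psi\circ S)^n(z_0)$, $0\le n\le N$, are at mutual distances at least $e^{-3(\log N)^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Here $C$ depends only on $M$ and the boxes. Let $L=\lfloor\log_2N\rfloor+1$ and $\rho_i=N^{-2i-1}$. Since $2/\log2<3$, we have $\rho_L\ge e^{-3(\log N)^2}$ for large $N$.

For $0\le i<L$, choose a finite family $\mathcal B_i$ of coordinate balls of radius $\rho_i$, lying in the boxes, such that the concentric balls $\frac14B$ cover $M$ and every metric ball of radius $\rho_i$ meets at most $C$ members of $\mathcal B_i$. For $B\in\mathcal B_i$ with center $x_B$, let $\xi_B$ be uniformly distributed in the ball of radius $\rho_i/N$ of $\R^d$. All these vectors are taken independent. Let $\tau_B$ be the time-one map of the field $w_{\xi_B}((x-x_B)/\rho_i)$. It is conservative, is supported in $B$, equals $x+\xi_B$ on $\frac12B$, and satisfies
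$$|D^k(\tau_B-\id)|\le CN^{-1}\rho_i^{1-k},\qquad k\le2.$$
Let $\psi_i$ be the composition of the maps $\tau_B$, $B\in\mathcal B_i$, in a fixed order, and let $\psi=\psi_0\circ\dots\circ\psi_{L-1}$.

When $\psi_i$ is applied to a point, at most $C$ factors act on it, and they move it by at most $C\rho_i/N$ in all. In particular, some factor $\tau_B$ is applied at a point of $\frac12B$. The chain rule gives $\|\psi-\id\|_{C^1}\le CL/N$ and $\|\psi-\id\|_{C^2}\le CL/(N\rho_L)$, which proves (a). It also shows that every composition of consecutive factors of $\psi$ is $2$-Lipschitz.

Fix $R\ge1$ such that the balls of $\mathcal B_i$ have diameter less than $R\rho_i/2$. For $q\ge1$ put $k=\lceil q/2\rceil$. We claim that, for $r>0$,
\begin{equation}\label{midpoint}
\PP\Big(\dist(z_0,z_q)<r,\ \ \dist(z_n,z_k)\ge R\rho_i\text{ for all }n\in[1,q]\setminus\{k\}\Big)\le C\Big(\frac{Nr}{\rho_i}\Big)^d.
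\end{equation}
For $B\in\mathcal B_i$, write $\psi=\psi'\circ\tau_B\circ\psi''$ and $g_B=\psi'\circ\psi''\circ S$. On the event in \eqref{midpoint}, there is $B\in\mathcal B_i$ such that $\tau_B$ is applied at a point of $\frac12B$ in the step that produces $z_k$. In the steps that produce the other $z_n$, $1\le n\le q$, it is applied outside $B$. Indeed, otherwise $z_n$ and $z_k$ would both lie in $\psi'(B)$, whose diameter is less than $R\rho_i$. Hence
$$z_q=g_B^{q-k}\big(\psi'(y+\xi_B)\big),\qquad\text{where }y=\psi''\circ S\circ g_B^{k-1}(z_0)\in\tfrac12B.$$
The point $y$ and the conservative map $g_B^{q-k}\circ\psi'$ do not depend on $\xi_B$. Condition on $z_0$ and on all the other parameters. Then $y+\xi_B$ has density at most $C(N/\rho_i)^d$, and it has to fall in a set of volume at most $Cr^d$. Moreover $\PP(y\in\frac12B)=\mu(\frac12B)$, and these volumes add up to at most $C$. This proves \eqref{midpoint}.

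Let $E_i$ be the event that $\dist(z_n,z_{n'})\ge R\rho_i$ whenever $0\le n<n'\le N$ and $n'-n<2^i$. The event $E_0$ is certain. Suppose that $E_i$ holds and $E_{i+1}$ fails. Then two points with time difference $q<2^{i+1}$ are within $R\rho_{i+1}$ of each other. Since $\lfloor q/2\rfloor<2^i$, the segment between them satisfies the second condition in \eqref{midpoint}. The sequence $(z_n)$ is stationary, so
$$\PP(E_i\setminus E_{i+1})\le CN^2\Big(\frac{N\rho_{i+1}}{\rho_i}\Big)^d\le CN^{-2}.$$
Thus $\PP(E_L)\ge1-CLN^{-2}$, and (b) follows because $2^L>N$.
\end{proof}

\subsection{2nd perturbation lemma}\label{second}

Fix a box $U'\subset U$ and a smooth vector field $Y$ supported in $U'$. Constants may now depend on these data. We want a divergence-free field that agrees with $Y$ on a given finite set. We start with a measurable one.

\begin{lemma}\label{rough}
Let $X\subset U$ be a non-empty set of at most $N$ points. There is a bounded measurable vector field $W$ on $\R^d$, vanishing outside $U'$, such that $\dv W=\dv Y$ in the sense of distributions and
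$$|W(y)|\le CN^{1/(d-1)}\dist(y,X).$$
\end{lemma}

\begin{proof}
Put $f=\dv Y$, $\varrho=\dist(\cdot,X)$ and $\kappa=N^{1/(d-1)}$. It is enough to show that
\begin{equation}\label{poincare}
\Big|\int uf\Big|\le C\kappa\int_{U'}\varrho\,|\nabla u|\qquad\text{for all }u\in C^\infty(\R^d).
\end{equation}
Indeed, by the Hahn--Banach theorem the functional $\varrho\nabla u\mapsto-\int uf$ is then represented by some $w\in L^\infty(U';\R^d)$ of norm at most $C\kappa$, and we take $W=\varrho w$.

Let $t$ be a regular value of $u$. Write $E=\{u>t\}\cap U'$, $\Sigma=\{u=t\}\cap U'$ and $\ell^d=\min(|E|,|U'\setminus E|)$. Let $O$ be the union of the open balls of radius $\theta\ell/\kappa$ centered at the points of $X$. Its volume is at most $C\theta^d\ell^d$, and the area of its boundary is at most $C\theta^{d-1}\ell^{d-1}$. If $\theta$ is small, both $E\setminus O$ and its complement in $U'$ have volume at least $\ell^d/2$. The relative isoperimetric inequality in the cube gives
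$$\ell^{d-1}\le C\,\mathcal H^{d-1}(\Sigma\setminus O)+C\theta^{d-1}\ell^{d-1}.$$
Fix $\theta$ so small that the last term can be absorbed. As $\varrho\ge\theta\ell/\kappa$ outside $O$, we get $\ell^d\le C\kappa\int_\Sigma\varrho\,d\mathcal H^{d-1}$. Since $\int_{U'}f=0$, we also have $|\int_Ef|\le C\ell^d$. Integration in $t$ and the coarea formula give \eqref{poincare}.
\end{proof}

Fix $s_0\le1$ with $10s_0<\dist(U',\partial U)$, and put $s_j=2^{-j}s_0$. Let $H_j$ be the completion of the space of smooth divergence-free fields with compact support in $U$, for the Hilbert norm
$$\|Z\|_{H_j}^2=\sum_{i=0}^{d+5}s_j^{2i-2-d}\,\|D^iZ\|_{L^2}^2.$$
The Sobolev embedding, after rescaling, gives
\begin{equation}\label{sobolev}
|D^iZ(x)|\le Cs_j^{1-i}\,\|Z\|_{H_j},\qquad i\le5.
\end{equation}

\begin{lemma}\label{interpolation}
Let $X\subset U$ consist of at most $N$ points at mutual distances greater than $2s_J$. There are fields $Z_j\in H_j$, $0\le j\le J$, such that
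$$\sum_{j=0}^JZ_j=Y\ \text{ on }X\qquad\text{and}\qquad\|Z_j\|_{H_j}^2\le CN^{1+2/(d-1)}.$$
\end{lemma}

\begin{proof}
We may assume that $X\neq\emptyset$. Let $\kappa=N^{1/(d-1)}$ and $\tilde Y=Y-W$, with $W$ as in Lemma~\ref{rough}. This field is divergence-free, is supported in $U'$, and satisfies
\begin{equation}\label{osc}
|\tilde Y|\le C\kappa,\qquad|\tilde Y(y)-Y(x)|\le C\kappa|y-x|\quad\text{for }x\in X.
\end{equation}
Let $\chi$ be a smooth radial probability density supported in the unit ball, and write $\chi_s=s^{-d}\chi(\cdot/s)$. Put $Z_0=\tilde Y*\chi_{s_0}$. Then $\|Z_0\|_{H_0}\le C\kappa$.

Now fix $1\le j\le J$ and write $s=s_j$. The vector field $\Gamma(y)=\int_s^{2s}y\,\chi_t(y)\,dt/t$ is odd, is supported in the ball of radius $2s$, and satisfies
$$\dv\Gamma=\chi_s-\chi_{2s},\qquad\|D^i\Gamma\|_{L^1}\le Cs^{1-i}.$$
Consider the antisymmetric matrix $A_{ab}=\tilde Y_a*\Gamma_b-\tilde Y_b*\Gamma_a$. Since $\dv\tilde Y=0$,
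$$\sum_b\partial_bA_{ab}=\tilde Y_a*(\chi_{s_j}-\chi_{s_{j-1}}).$$
Since $\int\Gamma=0$, estimate \eqref{osc} gives $|D^iA|\le C\kappa s^{2-i}$ within distance $3s$ of $X$. Take a cutoff function $\zeta_j$, equal to $1$ within distance $s$ of $X$ and supported within distance $3s$, with $|D^i\zeta_j|\le Cs^{-i}$. Define
$$(Z_j)_a=\sum_b\partial_b(\zeta_jA_{ab}).$$
This field is smooth, has compact support in $U$, and is divergence-free by antisymmetry. It satisfies $|D^iZ_j|\le C\kappa s^{1-i}$, and its support has volume at most $CNs^d$. Hence $\|Z_j\|_{H_j}^2\le CN\kappa^2$.

At a point $x\in X$, the sum $\sum_jZ_j(x)$ telescopes to $\tilde Y*\chi_{s_J}(x)$. By \eqref{osc}, the error $e(x)=Y(x)-\tilde Y*\chi_{s_J}(x)$ has norm at most $C\kappa s_J$. It vanishes if $\dist(x,U')>s_J$. To remove it, add to $Z_J$ the fields $w_{e(x)}((\cdot-x)/s_J)$, $x\in X$. Their supports are disjoint and contained in $U$, so the bound on $\|Z_J\|_{H_J}$ keeps the same form.
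\end{proof}

\section{Proof of Theorem~\ref{A}}

Theorem~\ref{A} and Corollary~\ref{lip} both follow from the next statement, which is proved in Section~\ref{last}.

\begin{proposition}\label{main}
Let $0\le c\le1/25$ and let $f$ be a test function. There are random conservative $C^2$ diffeomorphisms $h_N$ such that, as $N\to\infty$, $\|h_N-\id\|_c\to0$ in probability and
$$\sup_T\ \E\,\|A_N(h_N\circ T)f\|_{L^1}\longrightarrow0,$$
where the supremum is taken over all conservative maps.
\end{proposition}

Fix $T$. For a test function $f$ and $k\ge1$, the set
$$\mathcal U_{f,k}=\{h\in\DD_c:\ \mathcal E_f(h\circ T)<1/k\}$$
is open by Lemma~\ref{criterion}. Given $h\in\DD_c$, apply Proposition~\ref{main} to the map $h\circ T$. By Markov's inequality, there are conservative diffeomorphisms $h'$, with $\|h'-\id\|_c$ arbitrarily small, such that $h'\circ h\in\mathcal U_{f,k}$. The difference $h'\circ h-h=(h'-\id)\circ h$ is small in the same norm. Hence $\mathcal U_{f,k}$ is dense. The intersection of these countably many sets is residual, and $h\circ T$ is ergodic for each $h$ in it, by Lemma~\ref{criterion}. This proves Theorem~\ref{A}.

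For Corollary~\ref{lip}, note that the conservative Lipschitz maps form a closed subset of the Banach space of Lipschitz maps from $M$ to the ambient Euclidean space. The bi-Lipschitz homeomorphisms are open in this subset: a small Lipschitz perturbation of a bi-Lipschitz embedding is again one, and a continuous conservative map is onto. So both spaces are Baire. In each of them, the sets $\{\mathcal E_f<1/k\}$ are open by Lemma~\ref{criterion}. They are dense by Proposition~\ref{main}, because
$$\operatorname{Lip}(h'\circ T-T)\le C\,\|h'-\id\|_{C^1}\operatorname{Lip}(T).$$
We conclude as before.\qed

\section{Proof of Proposition~\ref{main}}\label{last}

Let $f=\dv Y$, with $Y$ supported in the box $U'\subset U$, and let $N$ be large. No constant in this section depends on $N$ or $T$.

\subsection{The random flow}

Let $J$ be the least integer such that $s_J\le e^{-4(\log N)^2}$, so that $J=O((\log N)^2)$. Put
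$$s=s_J,\qquad\varepsilon=N^{-1/10}.$$
For each $0\le j\le J$, choose an orthonormal basis of $H_j$ made of smooth compactly supported fields, and multiply it by $\varepsilon$. Denote the result by $(V_\alpha)_{\alpha\in I_j}$, the index sets being disjoint. By \eqref{sobolev} and Parseval's identity,
\begin{equation}\label{bessel}
\sum_{\alpha\in I_j}|D^iV_\alpha(x)|^2\le C\varepsilon^2s_j^{2-2i},\qquad i\le5.
\end{equation}
Let $\varphi^v_t$ be the flow \eqref{flow} driven by all these fields, extended to $M$ by the identity. We write $\varphi_t=\varphi^0_t$. By \eqref{liouville}, $\varphi_1$ is conservative.

\begin{lemma}\label{small}
With probability tending to $1$ as $N\to\infty$,
$$\sup_{0\le t\le1}\big(\|\varphi_t-\id\|_{C^1}+s\|\varphi_t-\id\|_{C^2}\big)\le N^{-1/11}.$$
\end{lemma}

\begin{proof}
Put $\beta=\varepsilon\sqrt{J+1}$. By \eqref{bessel} and the Cauchy--Schwarz inequality within each $I_j$, the fields $V_\alpha$ and the It\^o drift $b$ satisfy
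$$\Big(\sum_\alpha|D^iV_\alpha|^2\Big)^{1/2}+|D^ib|\le C\beta s^{1-i},\qquad1\le i\le3.$$
Let $u_1=D\varphi_t-I$, $u_2=sD^2\varphi_t$ and $u_3=s^2D^3\varphi_t$. They vanish at $t=0$. For a fixed $x$, denote by $\|u\|_p$ the $L^p(\PP)$ norm of $\sup_{t\le1}|u(t,x)|$. These norms are finite for $u_1,u_2,u_3$, since the coefficients have bounded derivatives. The differentiated equations and the Burkholder--Davis--Gundy inequality give
\begin{align*}
\|u_1\|_p&\le Cp\beta\,\big(1+\|u_1\|_p\big),\\
\|u_2\|_p&\le Cp\beta\,\big(\|u_2\|_p+(1+\|u_1\|_{2p})^2\big),\\
\|u_3\|_p&\le Cp\beta\,\big(\|u_3\|_p+\|u_2\|_{2p}(1+\|u_1\|_{2p})+(1+\|u_1\|_{3p})^3\big).
\end{align*}
As $J\beta\to0$, it follows that $\|u_i\|_p\le Cp\beta$ for $p=J+d+1$ and $i=1,2,3$.

Note that $sDu_i=u_{i+1}$. Morrey's inequality with exponent $d+1$ on cubes of side $s$, followed by H\"older's inequality, yields
$$\sup_x|u_i|^p\le C^ps^{-d}\int_U\big(|u_i|^p+|u_{i+1}|^p\big)\,dx,\qquad i=1,2.$$
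Since $s^{-d/p}\le C$, we obtain
$$\E\sup_{t,x}\big(|u_1|+|u_2|\big)\le Cp\beta\le CN^{-1/10}(\log N)^3.$$
The function $\varphi_t-\id$ vanishes outside $U$, so it is controlled by $u_1$. Markov's inequality ends the proof.
\end{proof}

\subsection{Comparison with two dissipative flows}\label{comparison}

Let $\mathcal O\subset M^N$ be the open set of configurations $\bx=(x_0,\dots,x_{N-1})$ such that $|x_n-x_{n'}|>2s$ whenever $n\ne n'$ and both points lie in $\overline U$. For a continuous path $\bX=(X^0_t,\dots,X^{N-1}_t)_{0\le t\le1}$ in $M^N$, set
$$\Sigma(\bX)=\sum_{n=0}^{N-1}\int_0^1f(X^n_t)\,dt.$$
Let $\Theta(\bX)=1$ if the path stays in $\mathcal O$, and $\Theta(\bX)=0$ otherwise. We denote by $\bX^v(\bx)$ the path $(\varphi^v_t(x_0),\dots,\varphi^v_t(x_{N-1}))_{0\le t\le1}$.

Let $\bx\in\mathcal O$. All our fields vanish outside $U$, so Lemma~\ref{interpolation} provides $a(\bx)\in\ell^2$ such that
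\begin{equation}\label{hide}
\sum_\alpha a^\alpha(\bx)V_\alpha(x_n)=Y(x_n)\quad\text{for all }n,
\end{equation}
and, for large $N$,
\begin{equation}\label{cost}
|a(\bx)|^2\le C\varepsilon^{-2}(J+1)N^{1+2/(d-1)}\le\Lambda:=N^{19/10}.
\end{equation}
Here we used $d\ge4$ and $\frac15+\frac53<\frac{19}{10}$. We take for $a(\bx)$ the solution of \eqref{hide} of least norm, which is a Borel function of $\bx$. Outside $\mathcal O$ we put $a=0$.

\begin{lemma}\label{twosided}
Let $\Psi_1,\Psi_2$ be non-negative Borel functions of paths. For all $\bx\in M^N$ and $v\in\R$,
$$\E\big[(\Theta\sqrt{\Psi_1\Psi_2})(\bX^0(\bx))\big]\le e^{v^2\Lambda/2}\ \E\big[\Psi_1(\bX^v(\bx))\big]^{1/2}\ \E\big[\Psi_2(\bX^{-v}(\bx))\big]^{1/2}.$$
\end{lemma}

\begin{proof}
We omit the fixed configuration $\bx$ from the notation. Let $a_t=a(\bX^0_t)$ and
$$R_v=\exp\Big(v\sum_\alpha\int_0^1a^\alpha_t\,dB^\alpha_t-\frac{v^2}2\int_0^1|a_t|^2dt\Big).$$
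Under the probability $R_v\PP$, the processes $\tilde B^\alpha_t=B^\alpha_t-v\int_0^ta^\alpha_r\,dr$ are independent Brownian motions. By \eqref{hide}, until $\bX^0$ leaves $\mathcal O$, each of its components solves \eqref{flow} with drift $vY$ and noise $\tilde B$. Pathwise uniqueness gives, for every $\Psi\ge0$,
$$\E\big[R_v\,(\Theta\Psi)(\bX^0)\big]=\E\big[(\Theta\Psi)(\bX^v)\big]\le\E\big[\Psi(\bX^v)\big].$$
The stochastic integrals cancel in the product $R_vR_{-v}$, so $\sqrt{R_vR_{-v}}\ge e^{-v^2\Lambda/2}$ by \eqref{cost}. It remains to apply the Cauchy--Schwarz inequality.
\end{proof}

The configuration in Lemma~\ref{twosided} is deterministic, while an orbit depends on the noise. We pass from one to the other by integrating over all configurations against a weight that concentrates on orbits.

\begin{lemma}\label{deviation}
Let $S$ be a conservative map. Let $x_0$ have law $\mu$ and be independent of the flow, and define $x_{n+1}=S(\varphi_1(x_n))$. Then the path $\bX=\bX^0(x_0,\dots,x_{N-1})$ satisfies, for all $\eta>0$,
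$$\PP\big(\Theta(\bX)=1,\ |\Sigma(\bX)|\ge\eta N\big)\le2\exp\big(-\eta^2N^{1/10}/8\big).$$
\end{lemma}

\begin{proof}
Let $q_\sigma$ be the heat kernel of $M$ at time $\sigma>0$. It has integral $1$ in each variable. Define a function of paths by
$$\Pi(\bX)=\prod_{n=0}^{N-2}q_\sigma\big(S(X^n_1),X^{n+1}_0\big).$$
For almost every realization of the noise,
\begin{equation}\label{normal}
\int\Pi(\bX^{-v}(\bx))\,d\mu^N(\bx)=1\qquad\text{and}\qquad\int(\Pi\,e^{v\Sigma})(\bX^v(\bx))\,d\mu^N(\bx)=1.
\end{equation}
For the first identity, integrate in $x_{N-1}$, then in $x_{N-2}$, and so on. For the second, note that $e^{v\Sigma(\bX^v(\bx))}=\prod_n\det D\varphi^v_1(x_n)$ by \eqref{liouville}, and integrate in the opposite order. Since $S$ is conservative,
$$\int q_\sigma\big(S(\varphi^v_1(x_n)),x_{n+1}\big)\det D\varphi^v_1(x_n)\,d\mu(x_n)=\int q_\sigma(S(y),x_{n+1})\,d\mu(y)=1,$$
and the last integral is $\int\det D\varphi^v_1\,d\mu=1$.

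Apply Lemma~\ref{twosided} with $\Psi_1=\Pi e^{v\Sigma}$ and $\Psi_2=\Pi$. Integrating in $\bx$, and using the Cauchy--Schwarz inequality and \eqref{normal}, we get
$$\E\int\big(\Theta\,e^{v\Sigma/2}\,\Pi\big)(\bX^0(\bx))\,d\mu^N(\bx)\le e^{v^2\Lambda/2}.$$
The left-hand side is the expectation of $(\Theta e^{v\Sigma/2})(\bX^0(\bx^\sigma))$. Here $\bx^\sigma$ is, conditionally on the flow, the Markov chain that starts at $x_0$ and has transition density $q_\sigma(S(\varphi_1(x)),\cdot)$.

Conditionally on the flow, all the points $x_n^\sigma$ and $x_n$ have law $\mu$. Lusin's theorem for $S\circ\varphi_1$ and induction on $n$ then show that $x^\sigma_n\to x_n$ in probability as $\sigma\to0$. Since $\mathcal O$ is open, the function $\bx\mapsto(\Theta e^{v\Sigma/2})(\bX^0(\bx))$ is lower semicontinuous. Fatou's lemma gives
$$\E\big[\Theta(\bX)\,e^{v\Sigma(\bX)/2}\big]\le e^{v^2\Lambda/2}.$$
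Markov's inequality with $v=\pm\eta N/(2\Lambda)$ bounds the probability in the statement by $2\exp(-\eta^2N^2/(8\Lambda))$.
\end{proof}

\subsection{Construction of $h_N$}

Take $\psi$ as in Lemma~\ref{separation}, independent of the flow, and define
$$h_N=\psi\circ\varphi_1.$$
Let $\mathcal G$ be the event of Lemma~\ref{small}. On $\mathcal G$, Lemma~\ref{separation}(a) and the chain rule give
$$\|h_N-\id\|_{C^1}+s\|h_N-\id\|_{C^2}\le CN^{-1/11}.$$
By the choice of $J$, we have $1/\omega_c(s)\le CN^{2c}$. So \eqref{interp} yields $\|h_N-\id\|_c\le CN^{2c-1/11}$ on $\mathcal G$. This tends to zero for $c\le1/25$, and the first assertion of Proposition~\ref{main} follows.

\subsection{Estimation of the averages}

Let $T$ be conservative, and let $z_0$ have law $\mu$ and be independent of $\psi$ and of the flow. Put
$$z_n=(h_N\circ T)^n(z_0),\qquad x_n=T(z_n),\qquad\bX=\bX^0(x_0,\dots,x_{N-1}).$$

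Condition on the flow and apply Lemma~\ref{separation} with $S=\varphi_1\circ T$. Outside an event of probability at most $1/N$, the points $z_1,\dots,z_N$ are at mutual distances at least $e^{-3(\log N)^2}$. On $\mathcal G$, the map $\psi\circ\varphi_1\circ\varphi_t^{-1}$ is $CN^{-1/11}$-close to the identity in the $C^1$ topology, and it sends $\varphi_t(x_n)$ to $z_{n+1}$. Recall that $s\le e^{-4(\log N)^2}$. So, when $\mathcal G$ occurs and the points $z_n$ are separated as above,
$$\Theta(\bX)=1\qquad\text{and}\qquad\Big|\frac1N\Sigma(\bX)-A_N(h_N\circ T)f(z_0)\Big|\le CN^{-1/11}.$$

Now condition on $\psi$ instead. The point $x_0=T(z_0)$ has law $\mu$ and is independent of the flow, and $x_{n+1}=(T\circ\psi)(\varphi_1(x_n))$. Thus Lemma~\ref{deviation} applies with $S=T\circ\psi$. For each $\eta>0$ and all large $N$ we obtain
$$\PP\big(|A_N(h_N\circ T)f(z_0)|\ge2\eta\big)\le\PP(\mathcal G^c)+\frac1N+2\exp\big(-\eta^2N^{1/10}/8\big).$$
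The right-hand side does not depend on $T$ and tends to zero. As $f$ is bounded and $\eta$ is arbitrary, Proposition~\ref{main} is proved.\qed

\begin{remark}
The argument needs the bound $\Lambda$ in \eqref{cost} to be $o(N^2)$. For $d=3$ the exponent in Lemma~\ref{interpolation} is already equal to $2$. This is the reason for the hypothesis $d\ge4$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Av} A. Avila, \emph{On the regularization of conservative maps}, Acta Math. 205 (2010), 5--18.

\bibitem{ACW} A. Avila, S. Crovisier, A. Wilkinson, \emph{Diffeomorphisms with positive metric entropy}, Publ. Math. IH\'ES 124 (2016), 319--347.

\bibitem{AABT} A. Azevedo, D. Azevedo, M. Bessa, M. J. Torres, \emph{Genericity of ergodicity for Sobolev homeomorphisms}, arXiv:2504.18993.

\bibitem{BC} C. Bonatti, S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. 158 (2004), 33--104.

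\bibitem{DZ} G. Da Prato, J. Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, Cambridge University Press, 1992.

\bibitem{DMRT} R. Dur\'an, M. A. Muschietti, E. Russ, P. Tchamitchian, \emph{Divergence operator and Poincar\'e inequalities on arbitrary bounded domains}, Complex Var. Elliptic Equ. 55 (2010), 795--816.

\bibitem{ES} D. J. Evans, D. J. Searles, \emph{The fluctuation theorem}, Adv. Phys. 51 (2002), 1529--1585.

\bibitem{Ja} C. Jarzynski, \emph{Nonequilibrium equality for free energy differences}, Phys. Rev. Lett. 78 (1997), 2690--2693.

\bibitem{KL} K. Khodjasteh, D. A. Lidar, \emph{Fault-tolerant quantum dynamical decoupling}, Phys. Rev. Lett. 95 (2005), 180501.

\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{LSSW} F. Ledrappier, M. Shub, C. Sim\'o, A. Wilkinson, \emph{Random versus deterministic exponents in a rich family of diffeomorphisms}, J. Stat. Phys. 113 (2003), 85--149.

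\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{OU} J. C. Oxtoby, S. M. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941), 874--920.

\bibitem{Pf} C.-E. Pfister, \emph{On the symmetry of the Gibbs states in two dimensional lattice systems}, Comm. Math. Phys. 79 (1981), 181--188.

\bibitem{RY} D. Revuz, M. Yor, \emph{Continuous Martingales and Brownian Motion}, 3rd ed., Springer, 1999.

\bibitem{TL} D. Tang, Z. Li, \emph{Generic ergodicity of volume-preserving $C^1$ diffeomorphisms}, arXiv:2612.44215.

\bibitem{VKL} L. Viola, E. Knill, S. Lloyd, \emph{Dynamical decoupling of open quantum systems}, Phys. Rev. Lett. 82 (1999), 2417--2421.

\bibitem{Y} J.-C. Yoccoz, \emph{Travaux de Herman sur les tores invariants}, Ast\'erisque 206 (1992), 311--344.

\end{thebibliography}

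\end{document}
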